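\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\conv}{\overline{\operatorname{conv}}}
\newenvironment{proof}[1][Proof]{\noindent{\bf #1:} }{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

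\begin{document}

\title{Gradient models with non-convex potentials:\\
analyticity and uniqueness at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the interface model on $\Z^d$, $d\geq2$, with energy $\beta\sum_eV(\nabla_e\phi)$, and ask whether it has a phase transition at zero tilt. The ergodic Gibbs measure is known to be unique when $V$ is uniformly convex, while Biskup and Koteck\'y found non-convex potentials for which it is not. Earlier proofs that the free energy is analytic require the model to be close to a Gaussian one. We show that there is no phase transition, at any temperature and in any dimension, if $V(t)=\Phi(t^2)$ and $\Phi'$ maps the right half-plane holomorphically into a sector $|\arg z|\leq\theta<\frac\pi2$. The partition function then has no zeros for $|\arg\beta|<\frac\pi2-\theta$, the free energy is holomorphic there, and the tempered ergodic Gibbs measure with zero tilt is unique and depends analytically on $\beta$. The assumption involves neither convexity nor smallness. It covers the potentials $(1+t^2)^\alpha$ of Brydges, Spencer and Ye, the potentials $t^2+K\log(1+t^2)$ for every $K>0$, and non-convex potentials that are not Gaussian mixtures. The proof views the model as an average of elliptic problems with affine complex coefficients, and carries a sign condition given by the energy identity through this average.
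\end{abstract}

\section{Introduction}

\subsection{Gradient models and their phase transitions}

Gradient models are the standard effective description of an interface between two phases; general accounts are given in \cite{Fu,Sh}. The interface is a function $\phi:\Z^d\to\R$, with $d\geq2$. Its energy depends only on the differences $\nabla_e\phi=\phi(x+{\bf e}_i)-\phi(x)$ along the edges $e=(x,x+{\bf e}_i)$. For a finite set $\Lambda\subset\Z^d$, let $E(\Lambda)$ be the set of edges with at least one endpoint in $\Lambda$. An even potential $V$ and an inverse temperature $\beta$ define the partition function
\be\label{Z}
Z_\Lambda(\beta):=\int_{\R^\Lambda}\exp\Bigl(-\beta\sum_{e\in E(\Lambda)}V(\nabla_e\phi)\Bigr)\,d\phi,
\qquad \phi=0\ \text{ outside }\Lambda .
\ee
The infinite system is described by two objects.
\begin{enumerate}
\item The free energy
\be\label{P}
P(\beta):=\lim_{L\to\infty}P_L(\beta),\qquad P_L(\beta):=L^{-d}\log Z_{\Lambda_L}(\beta),\qquad\Lambda_L:=\{1,\dots,L\}^d .
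\ee
\item The gradient Gibbs measures. These are the probability measures $\nu$ on gradient fields $\eta=\nabla\phi$ such that, for each finite $\Lambda$, the conditional law of $\phi$ in $\Lambda$ given $\phi$ outside $\Lambda$ has a density proportional to the integrand in \eqref{Z}. Here $\phi$ is defined up to an additive constant. We call $\nu$ \emph{ergodic} if it is invariant and ergodic under the shifts $\tau_x$, $x\in\Z^d$. It has \emph{zero tilt} if $\nu(\eta_e)=0$ for all $e$.
\end{enumerate}
We write $\nu(B)$ for the expectation of $B$ under $\nu$.

A phase transition appears as a singularity of $P$, or as the coexistence of several ergodic Gibbs measures with the same tilt. We are concerned with the problem of excluding both, at zero tilt, for potentials that are neither convex nor close to a quadratic function.

\subsection{Existing results}

The role of convexity is shown by the following results of Funaki and Spohn \cite{FS} and of Biskup and Koteck\'y \cite{BK}.

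\begin{theorem}\label{known}
{\rm(i)} If $V\in C^2(\R)$ is even and $0<c\leq V''\leq C$, then for each $\beta>0$ and each tilt there is exactly one ergodic gradient Gibbs measure with finite second moments.

{\rm(ii)} Let $d=2$, $\beta=1$ and
\be\label{BKpot}
e^{-V(t)}=p\,e^{-\kappa_1t^2/2}+(1-p)\,e^{-\kappa_2t^2/2}.
\ee
If $\kappa_1/\kappa_2$ is large, then for some $p\in(0,1)$ there are two distinct ergodic gradient Gibbs measures with zero tilt.
\end{theorem}

Sheffield \cite{Sh} extended (i) to general convex potentials. Two questions have remained.

The first is uniqueness without convexity. Cotar and Deuschel \cite{CD}, following \cite{CDM}, obtain it for perturbations of convex potentials under a high temperature condition. At low temperature, Adams, Koteck\'y and M\"uller \cite{AKM} prove strict convexity of the surface tension near zero tilt. For the family \eqref{BKpot}, Buchholz \cite{Bu} proves uniqueness for all $p$ outside a countable set. A basic test case is
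\be\label{BSpot}
V(t)=(1+t^2)^\alpha-1,\qquad 0<\alpha<\tfrac12 ,
\ee
studied by Brydges and Spencer \cite{BrS} and by Ye \cite{Ye}. For this potential, as for the Gaussian mixtures of \cite{BS}, it is known that each ergodic Gibbs measure with zero tilt scales to a Gaussian free field. To our knowledge, it has not been decided whether there is only one such measure.

The second is analyticity, which is a difficulty even for convex $V$. Gradient fields are massless, and their correlations decay like $|x|^{-d}$. Non-perturbative proofs of analyticity that rest on exponential mixing, such as \cite{Ott}, are therefore unavailable. Renormalization group methods give analyticity for small perturbations of the Gaussian model \cite{GK,BY}. Away from it, homogenization gives regularity of finite order, such as the $C^2$ dependence on the tilt proved in \cite{AW} for uniformly convex $V$. Apart from homogeneous potentials, for which $\beta$ can be scaled out, we know of no earlier proof that $P$ is analytic outside a perturbative regime.

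\subsection{Main results and outline}

Let $\HH:=\{z\in\C:\re z>0\}$. We work under a \emph{sector assumption}. We suppose that $V(t)=\Phi(t^2)$, where $\Phi$ is real and continuous on $[0,\infty)$ with $\Phi(0)=0$, that $\Phi'$ extends from $(0,\infty)$ to a holomorphic function on $\HH$, and that
\be\label{SA}
\Phi'(u)\neq0\quad\text{and}\quad|\arg\Phi'(u)|\leq\theta,\qquad u\in\HH,\tag{SA}
\ee
for some $0<\theta<\frac\pi2$. We set
\be
\Sigma:=\Bigl\{\beta\in\C\setminus\{0\}:\ |\arg\beta|<\frac\pi2-\theta\Bigr\}.
\ee

\begin{theorem}\label{main1}
Assume \eqref{SA}. For every finite $\Lambda\subset\Z^d$, the function $Z_\Lambda$ has no zero in $\Sigma$. The limit \eqref{P} exists for all $\beta>0$ and extends holomorphically to $\Sigma$.
\end{theorem}

For the second result, fix $r\geq2$ such that $V(t)\leq C(1+|t|^r)$, and call a shift invariant measure \emph{tempered} if $\nu(|\eta_e|^r)<\infty$ for all $e$. One can always take $r=4$, and $r=2$ if $V$ grows at most quadratically. By a \emph{linear form} on gradient fields we mean a finite sum $\ell(\eta)=\sum_e\ell_e\eta_e$ with real coefficients.

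\begin{theorem}\label{main2}
Assume \eqref{SA}. For every $\beta>0$ there is exactly one tempered ergodic gradient Gibbs measure $\mu_\beta$ with zero tilt. All its moments are finite. For every linear form $\ell$, the functions $\beta\mapsto\mu_\beta(e^{i\ell})$ and $\beta\mapsto\mu_\beta(\ell^2)$ extend holomorphically to $\Sigma$, where they satisfy $|\mu_\beta(e^{i\ell})|\leq1$ and $\re\mu_\beta(\ell^2)\geq0$.
\end{theorem}

The potentials \eqref{BSpot} satisfy \eqref{SA}, so both questions are settled for them, for all $\alpha$, $\beta$ and $d$. We make no claim about non-zero tilts, or about analyticity for convex potentials that do not satisfy \eqref{SA}.

One ingredient of the proofs parallels an idea introduced by Bachmayr, Cohen and Migliorati \cite{BCM} for a different purpose, the polynomial approximation of solutions to $-{\rm div}(a\nabla u)=f$ with $a=\bar a+\sum_jy_j\psi_j$. They treat all parameters $y_j$ together by energy estimates. As a result, the ranges $\rho_j$ granted to the parameters are constrained only by a pointwise inequality $\sum_j\rho_j|\psi_j|\leq\delta\bar a$ with $\delta<1$, and the norms of the $\psi_j$ need not be summable. This is what a shift invariant system calls for, since it has one parameter per edge and none is smaller than the others.

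We regard the gradient model as an average of Gaussian fields whose conductances are such affine parameters, now complex. The energy identity gives a sign condition on the whole parameter domain. A weighted ellipticity assumption, analogous to the pointwise inequality, tells which perturbations cannot create zeros. An $\ell^2$ energy bound excludes the breaking of the symmetry $\phi\mapsto-\phi$. The main new step is to show that the sign condition survives the averaging, although the averages are taken with complex measures.

We borrow several ideas. Representations by real random conductances are the basis of \cite{BK,BS,BrS,Ye,Bu}, and the mixing laws that we start from are the gamma convolutions of Thorin and Bondesson \cite{Bo}. Preserving a half-plane property one variable at a time is the scheme of Lieb and Sokal \cite{LS}, and propagating a bound on logarithmic derivatives is that of the barrier method \cite{MSS}. Barvinok \cite{Ba} proved that Gaussian integrals of products of quadratic functions do not vanish under a smallness condition. Deducing uniqueness from differentiability of the free energy is classical, see \cite{Ge}.

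In \S2, we prove a theorem on Gaussian integrals that does not involve the lattice. We deduce Theorem \ref{main1} in \S3 and Theorem \ref{main2} in \S4. Examples are discussed in \S5.

\section{Absence of complex zeros}

Let $\cP$ be the set of holomorphic functions on $\HH$ with non-negative real part. By the Schwarz--Pick lemma, every $g\in\cP$ satisfies
\be\label{pick}
|g(z)|\leq|g(1)|\,\frac{1+|z|^2}{\re z},\qquad|g'(z)|\leq\frac{\re g(z)}{\re z},\qquad z\in\HH .
\ee
Let $\cC$ be the set of continuous functions $\Phi:[0,\infty)\to\C$ whose derivative on $(0,\infty)$ is the restriction of an element of $\cP$. For such functions $\re\Phi$ is non-decreasing, so that $e^{-\Phi}$ is bounded.

We denote by $\cA$ the set of complex quadratic forms on $\R^N$ with positive definite real part. It is open and convex. The notation $q\geq0$ means that $q$ is a real, positive semidefinite quadratic form. A \emph{weight} is a bounded continuous function $w:\R^N\to\C$ with $w(0)\neq0$, and an \emph{observable} is a measurable function $O:\R^N\to\C$ of at most polynomial growth. For $Q\in\cA$ we set
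\be
Z_w(Q):=\int_{\R^N}w\,e^{-Q}\,dx,\qquad\langle O\rangle_{w,Q}:=\frac1{Z_w(Q)}\int_{\R^N}O\,w\,e^{-Q}\,dx .
\ee
We say that $w$ is \emph{stable} if
\be\label{stable}
Z_w(Q)\neq0\quad\text{and}\quad\re\langle q\rangle_{w,Q}\geq0\qquad\text{for all }Q\in\cA\text{ and }q\geq0 .
\ee
The first example comes from the energy identity.

\begin{lemma}\label{energy}
The weight $w=1$ is stable. If $Q(x)=\frac12x\cdot Ax\in\cA$ with $A$ symmetric, and if $\ell\neq0$ and $\ell'$ are real linear forms, then
\be\label{gauss}
\langle\ell\ell'\rangle_{1,Q}=\ell'(v),\qquad\re\langle\ell^2\rangle_{1,Q}>0,\qquad\langle e^{i\ell}\rangle_{1,Q}=e^{-\frac12\langle\ell^2\rangle_{1,Q}},
\ee
where $v\in\C^N$ is the solution of $Av=\ell$.
\end{lemma}

\begin{proof}
If $Av=\ell$, testing with $\bar v$ gives
\be
\re\ell(v)=\re\ell(\bar v)=\bar v\cdot(\re A)v .
\ee
Hence $A$ is invertible, and $\re\ell(v)>0$ for $\ell\neq0$. The identity $Z_1(Q)^2\det A=(2\pi)^N$ and the two equalities in \eqref{gauss} are classical for real $A$, and extend to $\cA$ by analytic continuation. Finally, every $q\geq0$ is a sum of squares of real linear forms.
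\end{proof}

The next lemma is the core of the argument. It says that certain complex measures on a half-line act on $\cP$ as probability measures do. Its proof uses the flows generated by elements of $\cP$, see \cite{BP} for their general theory.

\begin{lemma}\label{flow}
Let $f$ be holomorphic without zeros on $\HH$, and assume that $\varphi:=-f'/f$ satisfies $\re\varphi\geq\delta>0$. Then
\be
R(z):=\int_0^\infty f(z+y)\,dy
\ee
has no zero in $\HH$, and $|R|$ is decreasing on $(0,\infty)$. Moreover, for every $g\in\cP$, the function
\be
G(z):=\frac1{R(z)}\int_0^\infty f(z+y)\,g(z+y)\,dy
\ee
belongs to $\cP$.
\end{lemma}

\begin{proof}
Let $X\in\cP$ be bounded and let $z\in\HH$. The solution of $\dot\zeta=X(\zeta)$, $\zeta(0)=z$, has a non-decreasing real part and bounded speed, so it exists for all positive times. If $U$ is holomorphic on $\HH$ and grows at most polynomially on $\{\re\zeta\geq\re z\}$, then integrating the derivative of $e^{-t}U(\zeta(t))$ gives
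\be\label{resolvent}
U(z)=\int_0^\infty e^{-t}\,(U-XU')(\zeta(t))\,dt .
\ee
We use this identity twice.

The assumption on $\varphi$ implies $|f(z+y)|\leq e^{-\delta y}|f(z)|$ for $y\geq0$. Thus $R$ is holomorphic with $R'=-f$, and $K:=R/f$ satisfies
\be
|K|\leq\delta^{-1},\qquad K-\varphi^{-1}K'=\varphi^{-1}.
\ee
The function $\varphi^{-1}$ is bounded and has positive real part. By \eqref{resolvent} with $X=\varphi^{-1}$ and $U=K$, we find that $\re K>0$. Therefore $R$ has no zero, and $|R|$ is decreasing on $(0,\infty)$ because $R'/R=-1/K$.

Next, $G$ is holomorphic and $G-KG'=g$. We have
\be
|G(\zeta)|\leq|K(\zeta)|^{-1}\int_0^\infty e^{-\delta y}|g(\zeta+y)|\,dy .
\ee
Since $g$ and $1/K$ belong to $\cP$, it follows from \eqref{pick} that $G$ grows at most polynomially on $\{\re\zeta\geq\re z\}$. By \eqref{resolvent} with $X=K$ and $U=G$, we conclude that $\re G\geq0$.
\end{proof}

We can now state the main result of this section. We write $\conv$ for the closed convex hull in $\C$.

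\begin{theorem}\label{hull}
Let $w$ be a stable weight, let $q_1,\dots,q_m\geq0$ and let $\Phi_1,\dots,\Phi_m\in\cC$. Then the weight $\tilde w:=w\exp\bigl(-\sum_j\Phi_j(q_j)\bigr)$ is stable. For every $Q\in\cA$ and every observable $O$,
\be\label{hulleq}
\langle O\rangle_{\tilde w,Q}\in\conv\Bigl\{\langle O\rangle_{w,\,Q+\sum_jy_jq_j}\ :\ y_1,\dots,y_m\in\overline\HH\Bigr\}.
\ee
\end{theorem}

\begin{proof}
The statement can be iterated, so we may take $m=1$ and write $q=q_1$, $\Phi=\Phi_1$. Call a bounded continuous function $F:[0,\infty)\to\C$ with $F(0)\neq0$ \emph{admissible} if, for every stable $w$, the weight $\tilde w=wF(q)$ satisfies $Z_{\tilde w}\neq0$ on $\cA$ and \eqref{hulleq}. Choosing for $O$ a non-negative quadratic form shows that $\tilde w$ is then stable. Hence products of admissible functions are admissible. Non-zero constants and the functions $e^{-cu}$ with $c\in\overline\HH$ are clearly admissible. We have to show that $e^{-\Phi}$ is admissible.

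\smallskip
\emph{Step 1: the function $F(u)=(u+a)^{-\alpha}$ is admissible if $a\in\HH$ and $\alpha>0$.} By taking products, we may assume that $\alpha\leq1$. We have $\Gamma(\alpha)F(u)=\int_0^\infty y^{\alpha-1}e^{-(u+a)y}dy$. Therefore, with
\be
f(y):=y^{\alpha-1}e^{-ay}Z_w(Q+yq),\qquad g(y):=\langle O\rangle_{w,Q+yq},\qquad y\in\HH,
\ee
Fubini's theorem gives
\be
\Gamma(\alpha)Z_{\tilde w}(Q)=\int_0^\infty f(y)\,dy,\qquad
\Gamma(\alpha)\int_{\R^N}O\,\tilde w\,e^{-Q}\,dx=\int_0^\infty f(y)g(y)\,dy .
\ee
Since $w$ is stable, $f$ has no zero, and
\be
-\frac{f'(y)}{f(y)}=\frac{1-\alpha}y+a+\langle q\rangle_{w,Q+yq}
\ee
has real part at least $\re a$. We apply Lemma \ref{flow} at a real point $z$ and let $z\downarrow0$. As $|R|$ is positive and decreasing, we obtain $Z_{\tilde w}(Q)\neq0$. We also obtain $\re\langle O\rangle_{\tilde w,Q}\geq0$ whenever $\re g\geq0$ on $\HH$. Applied to the observables $c_1O+c_2$, this shows that every closed half-plane containing $g(\HH)$ contains $\langle O\rangle_{\tilde w,Q}$, which proves \eqref{hulleq}.

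\smallskip
\emph{Step 2: limits.} Let $F_n$ be admissible and uniformly bounded, and suppose that $F_n\to F$ pointwise, where $F$ is continuous and $F(0)\neq0$. Then $Z_{wF_n(q)}\to Z_{wF(q)}$ locally uniformly on $\cA$. The limit is not identically zero, because
\be
(s/\pi)^{N/2}Z_{wF(q)}(s|x|^2)\to w(0)F(0)\qquad\text{as }s\to+\infty .
\ee
By Hurwitz's theorem it has no zero in $\cA$. Then \eqref{hulleq} passes to the limit by dominated convergence, and $F$ is admissible.

\smallskip
\emph{Step 3: approximation.} By the Herglotz representation, there are $b\in\R$ and a finite positive measure $\omega$ on the circle $\R\cup\{\infty\}$ such that
\be
\Phi'(u)=ib+\int\frac{1+itu}{u+it}\,d\omega(t),\qquad u\in\HH,
\ee
where the kernel equals $u$ at $t=\infty$. For finite $t$ it equals $it+\frac{1+t^2}{u+it}$. Approximating $\omega$ weakly by measures with finite support in $\R$, we obtain functions
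\be
g_n(u)=ib_n+\sum_k\frac{\alpha_{n,k}}{u+it_{n,k}},\qquad b_n,\,t_{n,k}\in\R,\quad\alpha_{n,k}>0,
\ee
that converge to $\Phi'$ locally uniformly on $\HH$. For $\e>0$, the function
\be
F_{n,\e}(u):=\exp\Bigl(-\Phi(\e)-\int_0^ug_n(s+\e)\,ds\Bigr)
\ee
is a constant multiple of $e^{-ib_nu}\prod_k(u+\e+it_{n,k})^{-\alpha_{n,k}}$, so it is admissible by Step 1. It is bounded by $|e^{-\Phi(0)}|$. By Step 2, its limit $e^{-\Phi(u+\e)}$ as $n\to\infty$ is admissible, and so is the limit $e^{-\Phi(u)}$ as $\e\to0$.
\end{proof}

The following consequence allows for a degenerate quadratic part. It also allows for perturbations that are not in $\cC$, provided that they satisfy a weighted ellipticity assumption of the type used in \cite{BCM}.

\begin{corollary}\label{weighted}
Let $\Phi_j\in\cC$ and $q_j\geq0$ for $1\leq j\leq m$. Let $Q\geq0$, and let $\tilde q_k\geq0$ and $\rho_k>0$, $1\leq k\leq n$, satisfy
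\be\label{WEA}
\sum_k\rho_k\,\tilde q_k\leq Q .
\ee
Let $h_k$ be continuous on $[0,\infty)$, with a derivative that extends holomorphically to $\HH$ with $|h_k'|\leq1$. For complex numbers $z_k$ with $|z_k|\leq\rho_k$, define
\be
H:=Q+\sum_j\Phi_j(q_j)+\sum_kz_kh_k(\tilde q_k),
\ee
and assume that $(1+|x|^2)e^{-H}$ is integrable. Then $\int e^{-H}dx\neq0$, and the normalized averages with respect to $e^{-H}dx$ satisfy
\be\label{bounds}
|\langle e^{i\ell}\rangle|\leq1,\qquad\re\langle\ell^2\rangle\geq0
\ee
for every real linear form $\ell$. The case $Q=0$, $n=0$ is included.
\end{corollary}

\begin{proof}
The functions $\tilde\Phi_k(u):=\rho_ku+z_kh_k(u)$ belong to $\cC$, and
\be
H=\Bigl(Q-\sum_k\rho_k\tilde q_k\Bigr)+\sum_j\Phi_j(q_j)+\sum_k\tilde\Phi_k(\tilde q_k).
\ee
The first term is a non-negative form by \eqref{WEA}. Thus $w=e^{-H}$ is stable by Lemma \ref{energy} and Theorem \ref{hull}. For $s>0$, the derivative of $\log|Z_w(s|x|^2)|$ is $-\re\langle|x|^2\rangle_{w,s|x|^2}\leq0$. Letting $s\downarrow0$ gives $|\int e^{-H}dx|\geq|Z_w(|x|^2)|>0$. The bounds \eqref{bounds} hold for $\langle\cdot\rangle_{w,s|x|^2}$ by \eqref{gauss} and \eqref{hulleq}, and they pass to the limit.
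\end{proof}

\begin{remark}
Suppose that the integrability assumption holds on the whole polydisc $\{|z_k|\leq\rho_k\}$. By \eqref{bounds} and Parseval's identity, the Taylor coefficients $t_\nu$ of $z\mapsto\langle e^{i\ell}\rangle$, indexed by $\nu\in\N_0^n$, then satisfy $\sum_\nu(\rho^\nu|t_\nu|)^2\leq1$. This is a counterpart, for non-Gaussian fields, of the weighted summability estimate in \cite[\S2]{BCM}. As there, the bound does not depend on the number of parameters.
\end{remark}

\section{Analyticity of the free energy}

From now on we assume \eqref{SA} and set $\sigma:=2\theta/\pi<1$. We first record what this implies on the real line.

\begin{lemma}\label{growth}
The potential $V$ is increasing in $|t|$, and $c|t|^{2-2\sigma}-C\leq V(t)\leq C(1+t^4)$ for some $c,C>0$. For each $\lambda>1$ there is a constant $C_\lambda$ such that
\be\label{shift}
\lambda^{-1}V(t)-C_\lambda V(a)\leq V(t+a)\leq\lambda V(t)+C_\lambda V(a),\qquad t,a\in\R .
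\ee
\end{lemma}

\begin{proof}
We have $\Phi'>0$ on $(0,\infty)$ and $(\Phi')^{1/\sigma}\in\cP$. By \eqref{pick}, $|u\Phi''(u)|\leq\sigma\Phi'(u)$ for $u>0$. This gives $\Phi'(u)\geq\Phi'(1)u^{-\sigma}$ for $u\geq1$, and hence the lower bound on $V$. It also gives $\Phi'(su)\leq s\Phi'(u)$ for $s\geq1$. Therefore $V(st)\leq s^4V(t)$, which yields the upper bound. For $\delta>0$, we have $|t+a|\leq\max\{(1+\delta)|t|,(1+\delta^{-1})|a|\}$, so that
\be
V(t+a)\leq(1+\delta)^4V(t)+(1+\delta^{-1})^4V(a).
\ee
This is the second inequality in \eqref{shift}. The first follows on replacing $(t,a)$ by $(t+a,-a)$.
\end{proof}

Keeping only the edges $(x-{\bf e}_1,x)$ with $x\in\Lambda$, and taking the corresponding differences as variables, we find that
\be\label{upper}
|Z_\Lambda(\beta)|\leq\Bigl(\int_\R e^{-\re\beta\,V(t)}dt\Bigr)^{|\Lambda|},\qquad\re\beta>0 .
\ee
In the same way, $e^{-\beta\sum_eV(\nabla_e\phi)}$ has finite moments of all orders. Restricting $\phi$ to $[0,1]^\Lambda$ gives
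\be\label{lower}
Z_\Lambda(\beta)\geq e^{-2d\beta V(1)|\Lambda|},\qquad\beta>0 .
\ee

\begin{proof}[Proof of Theorem \ref{main1}]
For $\beta\in\Sigma$ we have $\beta\Phi\in\cC$. Corollary \ref{weighted}, with $Q=0$ and the forms $q_e=(\nabla_e\phi)^2$, shows that $Z_\Lambda(\beta)\neq0$. Thus $P_L$ extends holomorphically to the simply connected set $\Sigma$.

We next prove convergence for $\beta>0$. The functions $P_L$ are convex on $(0,\infty)$, and locally bounded uniformly in $L$ by \eqref{upper} and \eqref{lower}. Hence they are locally Lipschitz, uniformly in $L$. Fix $l\in\N$ and $\lambda>1$. The cube $\Lambda_L$ contains $n=\lfloor\frac{L+1}{l+1}\rfloor^d$ translates of $\Lambda_l$ that are pairwise disjoint and not adjacent. We restrict the heights at the remaining $L^d-nl^d$ sites to $[0,1]$, and apply \eqref{shift} to the edges joining these sites to the translates. This gives
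\be
\log Z_{\Lambda_L}(\beta)\geq n\log Z_{\Lambda_l}(\lambda\beta)-C(L^d-nl^d),
\ee
with $C$ independent of $l$ and $L$. Letting $L\to\infty$ and then $l\to\infty$, we get $\liminf_LP_L(\beta)\geq\limsup_lP_l(\lambda\beta)$. Letting $\lambda\downarrow1$ shows that the limit \eqref{P} exists.

Finally, $\re P_L$ is locally bounded from above on $\Sigma$, uniformly in $L$, by \eqref{upper}. Since $P_L(1)$ is bounded, the Borel--Carath\'eodory inequality shows that the $P_L$ are locally uniformly bounded. By Vitali's theorem they converge to a holomorphic function on $\Sigma$.
\end{proof}

\begin{remark}
The absence of zeros uses no property of the lattice. The same proof applies on any finite connected graph with at least one pinned vertex, and to vector valued fields with potential $\Phi(|\nabla_e\phi|^2)$.
\end{remark}

\section{Uniqueness of the Gibbs measure}

In this section $\beta>0$ is fixed until further notice. Let $\mu_L$ be the law of $\eta=\nabla\phi$ under the probability measure with partition function $Z_{\Lambda_L}(\beta)$. Under $\mu_L$, we have $\eta_e=0$ for $e\notin E(\Lambda_L)$. For a function $B$ of $\eta$, we write
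\be
S_LB:=\sum_{x\in\Lambda_L}B\circ\tau_x,\qquad\bar\mu_L(B):=L^{-d}\mu_L(S_LB).
\ee
We begin with a bound on moments.

\begin{lemma}\label{moments}
For every $k\geq1$, the moments $\mu_L(\eta_e^{2k})$ are bounded uniformly in $L$ and $e$.
\end{lemma}

\begin{proof}
Let $e\in E(\Lambda_L)$. The weight $w=e^{-\beta V(\nabla_e\phi)}$ is stable. We apply Theorem \ref{hull} to $w$, the potentials of all other edges, and $Q=s|\phi|^2$, and let $s\downarrow0$. This shows that
\be
\mu_L(\eta_e^{2k})\leq\sup_{Q'\in\cA}\bigl|\langle(\nabla_e\phi)^{2k}\rangle_{w,Q'}\bigr| .
\ee
By \eqref{gauss}, the image of the measure $e^{-Q'}d\phi$ under $\phi\mapsto\nabla_e\phi$ is a non-zero multiple of $e^{-ct^2}dt$ for some $c\in\HH$. It is thus enough to bound $I_k(c)/I_0(c)$ on $\HH$, where
\be
I_k(c):=\int_\R t^{2k}e^{-\beta V(t)-ct^2}dt=\int_0^\infty u^{k-\frac12}e^{-\beta\Phi(u)-cu}\,du .
\ee
These functions are continuous on $\overline\HH$, and $I_0$ has no zero there, by Corollary \ref{weighted} with $N=1$. The ratio is therefore bounded for bounded $c$.

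For large $|c|$, we may assume by conjugation that $\im c\geq0$. Let $\gamma:=\min\{\frac\pi4,\frac\pi2-\theta\}$. By \eqref{pick} applied to $(\Phi')^{1/\sigma}$, we have $|\Phi'(u)|\leq C(|u|^\sigma+|u|^{-\sigma})$ on the sector $|\arg u|\leq\gamma$. On this sector $\Phi(u)=u\int_0^1\Phi'(tu)\,dt$ tends to $0$ as $u\to0$, and has non-negative real part because $\gamma+\theta\leq\frac\pi2$. Rotating the contour to the ray $u=e^{-i\gamma}s/|c|$, $s>0$, gives
\be
|I_k(c)|=|c|^{-k-\frac12}\,\Bigl|\int_0^\infty s^{k-\frac12}e^{-\xi s}\,e^{-\beta\Phi(e^{-i\gamma}s/|c|)}\,ds\Bigr|,\qquad\xi:=e^{-i\gamma}\frac c{|c|}.
\ee
Here $|\xi|=1$ and $\re\xi\geq\sin\gamma$. By dominated convergence, $|c|^{k+\frac12}|I_k(c)|\to\Gamma(k+\frac12)$ as $|c|\to\infty$, uniformly in $\xi$. This also holds for $k=0$, and the lemma follows.
\end{proof}

We identify Gibbs measures through the response of the free energy to perturbations. Let $\cB$ be the set of bounded, uniformly continuous, real functions of finitely many $\eta_e$. With $b_i:=(0,{\bf e}_i)$, we define, for $\e\geq0$ and $B\in\cB$,
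\be
D:=\sum_{i=1}^d\eta_{b_i}^2,\qquad D_L:=\sum_{e\in E(\Lambda_L)}\eta_e^2,\qquad
p_L(\e,B):=L^{-d}\log\mu_L\bigl(e^{-\e D_L+S_LB}\bigr).
\ee
Let $\cL\subset\N$ be infinite. A shift invariant probability measure $\nu$ with $\nu(D)<\infty$ is said to be \emph{tangent along} $\cL$ if
\be\label{tangent}
\liminf_{L\in\cL}p_L(\e,B)\geq\nu(B)-\e\,\nu(D),\qquad\e\geq0,\quad B\in\cB .
\ee
Let $\cI$ be the $\sigma$-algebra of shift invariant events. We denote by $\cG$ the set of tempered, shift invariant gradient Gibbs measures such that $\nu(\eta_e\,|\,\cI)=0$ for all $e$. It contains all tempered ergodic gradient Gibbs measures with zero tilt.

\begin{lemma}\label{gibbs}
Every $\nu\in\cG$ is tangent along $\N$.
\end{lemma}

\begin{proof}
Fix $\e$ and $B$, and normalize $\phi$ by $\phi(0)=0$. We first construct an extension of the boundary values of $\phi$ that has small energy. By the mean ergodic theorem, $n^{-1}\phi(n{\bf e}_i)$ converges in $L^r(\nu)$. Shifting $\phi(n{\bf e}_i)-\phi(0)$ by ${\bf e}_j$ changes it by a difference of two values of $\eta$. The limit is therefore invariant under all shifts, and equals $\nu(\eta_{b_i}|\,\cI)=0$. By shift invariance and the triangle inequality,
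\be
m_L:=1+\max_{|x|_\infty\leq2L}\|\phi(x)\|_{L^r(\nu)}=o(L).
\ee
Let $h:=\chi\phi$, where $\chi(x):=\max\{0,1-{\rm dist}(x,\Z^d\setminus\Lambda_L)/m_L\}$. Then $h=\phi$ outside $\Lambda_L$. Let $\mathcal E$ be the sum of $|\nabla_eh|^r$ over the edges that belong to $E(\Lambda_L)$ or on which $S_LB$ depends. For large $L$, each term has bounded expectation, and only $O(m_LL^{d-1})$ terms are non-zero. Hence $\nu(\mathcal E)=o(L^d)$.

For $s>0$, let $Z^\phi(s,\e,B)$ be the integral of
\be
\exp\Bigl(-s\beta\sum_{e\in E(\Lambda_L)}V(\eta_e)-s\e D_L+S_LB\Bigr)
\ee
over the heights in $\Lambda_L$, with the heights outside $\Lambda_L$ given by $\phi$. The Gibbs property and Jensen's inequality give
\be\label{jensen}
\nu(S_LB-\e D_L)\leq\nu\bigl(\log Z^\phi(1,\e,B)-\log Z^\phi(1,0,0)\bigr).
\ee
In both integrals we write the configuration as $h+\phi'$, with $\phi'=0$ outside $\Lambda_L$. We use \eqref{shift} for $V$ and for $t^2$, and the uniform continuity and boundedness of $B$. We also use that for every $\delta>0$ there is $C_\delta$ with $V(a)+a^2\leq\delta+C_\delta|a|^r$. For all $\lambda>1$ and $\delta>0$, we obtain a constant $C$, independent of $L$ and $\phi$, such that
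\be\label{compare}
\begin{aligned}
\log Z^\phi(1,\e,B)&\leq\log Z^0(\lambda^{-1},\e,B)+\delta L^d+C\mathcal E,\\
\log Z^\phi(1,0,0)&\geq\log Z^0(\lambda,0,0)-\delta L^d-C\mathcal E .
\end{aligned}
\ee
The functions $s\mapsto L^{-d}\log Z^0(s,\e,B)$ and $s\mapsto L^{-d}\log Z^0(s,0,0)$ are convex. They are bounded on $[\frac12,2]$ uniformly in $L$, as in \eqref{upper} and \eqref{lower}, and hence uniformly Lipschitz near $s=1$. Moreover $L^dp_L(\e,B)=\log Z^0(1,\e,B)-\log Z^0(1,0,0)$. We insert \eqref{compare} into \eqref{jensen}, divide by $L^d$ and let $L\to\infty$. Letting then $\delta\downarrow0$ and $\lambda\downarrow1$ gives \eqref{tangent}.
\end{proof}

To determine a tangent measure, we need to perturb the energy by functions of several edges. Corollary \ref{weighted} allows this only after a quadratic term $\e D_L$ has been added, and only for perturbations of size $O(\e)$. The next proof shows that the error caused by this term is $o(\e)$, which is just enough.

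\begin{lemma}\label{unique}
There is at most one measure $\nu$ that is tangent along a given $\cL$. It satisfies $\nu(\eta_e\,|\,\cI)=0$ for all $e$.
\end{lemma}

\begin{proof}
Let $\nu$ be tangent along $\cL$. All limits in $L$ are taken along $\cL$. For $\e>0$, let $\mu_{L,\e}$ be the probability measure proportional to $e^{-\e D_L}\mu_L$, and let $\bar\mu_{L,\e}(B):=L^{-d}\mu_{L,\e}(S_LB)$. We set
\be
\Delta(\e):=\e\,\nu(D)+\limsup_Lp_L(\e,0).
\ee
By Jensen's inequality, $-p_L(\e,0)=L^{-d}\log\mu_{L,\e}(e^{\e D_L})\geq\e\bar\mu_{L,\e}(D)$. Together with \eqref{tangent}, this gives
\be\label{excess}
0\leq\Delta(\e)\leq\e\Bigl(\nu(D)-\liminf_L\bar\mu_{L,\e}(D)\Bigr)\leq\e\,\nu(D).
\ee

Let $B\in\cB$ with $|B|\leq b$, and suppose that for some $\rho>0$ and all $L$,
\be\label{nozero}
\mu_{L,\e}\bigl(e^{zS_LB}\bigr)\neq0,\qquad z\in\C,\quad|z|<\rho .
\ee
Then $F_L(z):=L^{-d}\log\mu_{L,\e}(e^{zS_LB})$ is holomorphic on this disc, with $F_L(0)=0$ and $\re F_L\leq b\rho$. By Carath\'eodory's inequality, its $k$-th Taylor coefficient has modulus at most $2b\rho^{1-k}$. For real $z$ with $|z|\leq\rho/2$, it follows that
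\be
F_L(z)\leq z\,\bar\mu_{L,\e}(B)+4bz^2/\rho .
\ee
On the other hand, $p_L(\e,zB)=p_L(\e,0)+F_L(z)$, so that $\liminf_LF_L(z)\geq z\nu(B)-\Delta(\e)$ by \eqref{tangent}. Taking $z=\pm\delta\rho$, we arrive at
\be\label{key}
\limsup_L|\bar\mu_{L,\e}(B)-\nu(B)|\leq\frac{\Delta(\e)}{\delta\rho}+4b\delta,\qquad0<\delta\leq\tfrac12 .
\ee

\smallskip
\emph{Step 1: $\Delta(\e)=o(\e)$ as $\e\to0$.} For an integer $n\geq1$, let
\be
h_n(u):=\int_0^u\Phi'(s)e^{-ns}ds,\qquad B:=\sum_{i=1}^dh_n(\eta_{b_i}^2)\in\cB .
\ee
For $u\in\HH$ and $|z|\leq\beta\cos\theta$, we have
\be
\re\bigl(\beta\Phi'(u)-zh_n'(u)\bigr)\geq|\Phi'(u)|\,(\beta\cos\theta-|z|)\geq0 ,
\ee
so that $\beta\Phi-zh_n\in\cC$. Each edge appears at most once in $S_LB$. By Corollary \ref{weighted}, \eqref{nozero} holds with $\rho=\beta\cos\theta$, which does not depend on $\e$. Hence, by \eqref{excess} and \eqref{key},
\be\label{single}
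\lim_{\e\to0}\,\limsup_L|\bar\mu_{L,\e}(B)-\nu(B)|=0 .
\ee
Polynomials in $e^{-s}$ are dense in the $L^1$ space of the finite measure $\Phi'(s)e^{-s}ds$. Equivalently, the functions $h_n'$ span a dense subspace of $L^1(0,\infty)$. For each $M>0$, the function $\min\{u,M\}$ is therefore a uniform limit of linear combinations of the $h_n$, and \eqref{single} also holds for $B=\sum_i\min\{\eta_{b_i}^2,M\}$. Letting $M\to\infty$, we get
\be
\liminf_{\e\to0}\,\liminf_L\bar\mu_{L,\e}(D)\geq\nu(D),
\ee
and the claim follows from \eqref{excess}.

\smallskip
\emph{Step 2: even observables.} Let $\ell$ be a linear form with $\|\ell\|_1:=\sum_e|\ell_e|\leq M$, and let $\ell_x:=\ell\circ\tau_x$. The Cauchy--Schwarz inequality gives $|\ell(\eta)|^2\leq M\sum_e|\ell_e||\eta_e|^2$. Summing over the shifts,
\be\label{young}
\sum_{x\in\Z^d}|\ell_x(\eta)|^2\leq M^2\sum_e|\eta_e|^2 .
\ee
Thus the weighted ellipticity assumption \eqref{WEA} holds for $Q=\e D_L$, the forms $\ell_x^2$ with $x\in\Lambda_L$, and the weights $\rho=\e/M^2$. By Corollary \ref{weighted} with $h_k(u)=e^{-u}$, \eqref{nozero} holds for $B=e^{-\ell^2}$ and this $\rho$. Then \eqref{key} gives
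\be\label{even}
\limsup_L\bigl|\bar\mu_{L,\e}(e^{-\ell^2})-\nu(e^{-\ell^2})\bigr|\leq\omega_M(\e):=\inf_{0<\delta\leq1/2}\Bigl(\frac{M^2\Delta(\e)}{\delta\e}+4\delta\Bigr).
\ee
By Step 1, $\omega_M(\e)\to0$ as $\e\to0$. The measures $\bar\mu_{L,\e}$ do not depend on $\nu$, so any two tangent measures give the same expectation to $e^{-\ell^2}$ for every $\ell$. By uniqueness of the Laplace transform, they give the same law to $\ell^2$, and hence the same expectation to $\cos\ell$.

\smallskip
\emph{Step 3: odd observables.} Note that the bound \eqref{even} does not depend on the diameter of the support of $\ell$. For $\|\ell\|_1\leq M$ and $n\geq1$, let
\be
B_n:=n^{-d}\sum_{x\in\Lambda_n}\Bigl(e^{-(\ell-\ell_x)^2}-e^{-(\ell+\ell_x)^2}\Bigr).
\ee
We claim that
\be\label{odd}
|\bar\mu_{L,\e}(B_n)|\leq\frac{2M^2}{\e\,n^{d/2}} .
\ee
By Theorem \ref{hull} with $w=1$ and $Q=\e D_L$, it suffices to prove this bound for the average $\langle\cdot\rangle$ of any shift of $B_n$ under the Gaussian weights $\exp(-\sum_e(\e+y_e)\eta_e^2)$, with $y_e\in\overline\HH$. A shift of $B_n$ has the same form as $B_n$, so we consider $B_n$ itself.

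By \eqref{gauss}, $\langle e^{-\ell'^2}\rangle=(1+2\langle\ell'^2\rangle)^{-1/2}$ for any linear form $\ell'$. The function $(1+2z)^{-1/2}$ is $1$-Lipschitz on $\overline\HH$, so that $|\langle B_n\rangle|\leq4n^{-d}\sum_{x\in\Lambda_n}|\langle\ell\ell_x\rangle|$. Moreover $\langle\ell\ell_x\rangle=\ell_x(\nabla v)$, where $v$ vanishes outside $\Lambda_L$ and solves
\be
2\sum_e(\e+y_e)\nabla_ev\,\nabla_e\phi'=\ell(\nabla\phi')\qquad\text{for all }\phi'\text{ vanishing outside }\Lambda_L .
\ee
Testing with $\phi'=\bar v$ and taking real parts gives $\|\nabla v\|_{\ell^2}\leq M/(2\e)$. By \eqref{young},
\be
\sum_{x\in\Z^d}|\langle\ell\ell_x\rangle|^2\leq\frac{M^4}{4\e^2},
\ee
and \eqref{odd} follows by the Cauchy--Schwarz inequality.

Combining \eqref{even} and \eqref{odd}, we find that $\limsup_n|\nu(B_n)|\leq2\omega_{2M}(\e)$ for all $\e>0$. Hence $\nu(B_n)\to0$. Let $\gamma$ be the centered Gaussian law of variance $2$ on $\R$. Then
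\be
e^{-(s-t)^2}-e^{-(s+t)^2}=2\int\sin(ks)\sin(kt)\,d\gamma(k),\qquad s,t\in\R,
\ee
and the mean ergodic theorem yields
\be
0=\lim_{n\to\infty}\nu(B_n)=2\int\bigl\|\nu(\sin(k\ell)\,|\,\cI)\bigr\|_{L^2(\nu)}^2\,d\gamma(k).
\ee
The integrand is continuous in $k$, so $\nu(\sin(k\ell)\,|\,\cI)=0$ for all $k$. In particular $\nu(\sin\ell)=0$. With Step 2, this determines $\nu(e^{i\ell})$ for all $\ell$, and hence $\nu$. Taking $\ell=\eta_e$, dividing by $k$ and letting $k\to0$ gives $\nu(\eta_e\,|\,\cI)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{moments}, the measures $\bar\mu_L$ are tight. Let $\mu$ be a limit along a subsequence $\cL$. It is shift invariant, its moments are finite, and they are the limits of those of $\bar\mu_L$. The conditional laws in the definition of a Gibbs measure depend continuously on finitely many boundary differences, by \eqref{shift} and dominated convergence. Hence $\mu$ is a gradient Gibbs measure. By Jensen's inequality and Lemma \ref{moments},
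\be
p_L(\e,B)\geq\bar\mu_L(B)-\e\,\bar\mu_L(D)-O(L^{-1}),
\ee
so $\mu$ is tangent along $\cL$. Lemma \ref{unique} shows that $\mu\in\cG$. Every element of $\cG$ is tangent along $\cL$ by Lemma \ref{gibbs}, and therefore $\cG=\{\mu\}$. In particular, the whole sequence $\bar\mu_L$ converges to $\mu$.

Let $A\in\cI$ with $\mu(A)>0$. An invariant event agrees almost surely with a tail event \cite[Proposition 14.9]{Ge}, so $\mu(\cdot\,|A)$ is again a gradient Gibbs measure. It belongs to $\cG$ and thus equals $\mu$, which forces $\mu(A)=1$. Hence $\mu$ is ergodic. This proves existence and uniqueness, with $\mu_\beta:=\mu$.

We now let $\beta$ vary. By Theorem \ref{main1}, $\bar\mu_L(e^{i\ell})$ and $\bar\mu_L(\ell^2)$ extend holomorphically to $\Sigma$. By \eqref{bounds}, the first is bounded by $1$ and the second has non-negative real part. Both converge for $\beta>0$, and Vitali's theorem completes the proof.
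\end{proof}

The bounds in Theorem \ref{main2} do not depend on $\ell$. They therefore also control the fluctuations of the interface on large scales.

\begin{corollary}\label{variance}
For every linear form $\ell$ and every $\beta>0$,
\be\label{harnack}
\Bigl|\beta\frac d{d\beta}\mu_\beta(\ell^2)\Bigr|\leq\frac1{1-\sigma}\,\mu_\beta(\ell^2).
\ee
If $(\ell_n)$ is a sequence of linear forms such that $\mu_\beta(\ell_n^2)$ has a finite limit for all $\beta$ in some open interval, then it has a finite limit for all $\beta>0$, and this limit is analytic in $\beta$.
\end{corollary}

\begin{proof}
The map $z\mapsto z^{1-\sigma}$ sends $\HH$ onto $\Sigma$, so $z\mapsto\mu_{z^{1-\sigma}}(\ell^2)$ belongs to $\cP$. Both statements follow from \eqref{pick} and Vitali's theorem.
\end{proof}

\section{Examples}

For fixed $\theta$, sums and positive multiples of potentials satisfying \eqref{SA} again satisfy it. We discuss three families, and then the role of the half-plane.

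\subsection{Sub-quadratic potentials}

For $V(t)=(1+t^2)^\alpha-1$ with $0<\alpha<1$, we have $\Phi'(u)=\alpha(1+u)^{\alpha-1}$, and \eqref{SA} holds with $\theta=(1-\alpha)\frac\pi2$. The potential is non-convex when $\alpha<\frac12$.

\begin{corollary}
Let $d\geq2$ and $V(t)=(1+t^2)^\alpha-1$ with $0<\alpha<1$. The free energy is holomorphic in the sector $|\arg\beta|<\alpha\frac\pi2$. For every $\beta>0$, there is exactly one ergodic gradient Gibbs measure with zero tilt and finite second moments.
\end{corollary}

The case $\alpha=\frac12$ is the area functional, for which $V$ is convex and the new information is analyticity.

The same conclusions hold for $V(t)=|t|^{2\alpha}$. In that case $\sigma=1-\alpha$, and scaling gives $\mu_\beta(\ell^2)=\beta^{-1/\alpha}\mu_1(\ell^2)$. Thus \eqref{harnack} is an equality, and $\Sigma$ is the largest open sector around the positive axis on which $\re\mu_\beta(\ell^2)\geq0$.

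\subsection{Potentials with quadratic growth}

Let $V(t)=t^2+K\log(1+t^2)$ with $K>0$. Then $\Phi'(u)=1+K/(1+u)$ maps $\HH$ onto the disc with diameter $[1,1+K]$, so \eqref{SA} holds with $\sin\theta=K/(K+2)$. Since
\be
\min_{t\in\R}V''(t)=2-\frac K4,
\ee
the potential is non-convex for $K>8$, and the defect of convexity is arbitrarily large. Theorems \ref{main1} and \ref{main2} apply for all $K$ and all $\beta$. For large $K$, this includes the intermediate temperatures that lie outside the regimes of \cite{CD,CDM} and \cite{AKM}.

\subsection{Potentials that are not Gaussian mixtures}

Let $V(t)=|t|^3+K|t|^{1/2}$ with $K>0$. Then $\Phi'(u)=\frac32u^{1/2}+\frac K4u^{-3/4}$, and \eqref{SA} holds with $\theta=\frac{3\pi}8$. This potential is concave for small positive $t$. Moreover $e^{-\beta V}$ decays faster than every Gaussian, so it is not a positive mixture of centered Gaussians. Neither convexity nor the real conductance representation of \cite{BK,BS,Bu} is available, while our results apply with $r=3$.

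\subsection{The role of the half-plane}

For the potential \eqref{BKpot} with $\kappa_1>\kappa_2$, we have
\be
\Phi'(u)=\frac{\kappa_2+\kappa_1W(u)}{2(1+W(u))},\qquad W(u):=\frac p{1-p}\,e^{-(\kappa_1-\kappa_2)u/2}.
\ee
This function is positive on $[0,\infty)$, and tends to $\kappa_2/2$ as $\re u\to\infty$. For every $\theta>0$, it is therefore holomorphic with $|\arg\Phi'|\leq\theta$ on some thin sector around the positive axis. Yet uniqueness can fail, by Theorem \ref{known}(ii). So the half-plane $\HH$ in \eqref{SA} cannot be replaced by an arbitrary sector around the positive axis. We do not know how far its opening can be reduced.

\begin{thebibliography}{99}

\bibitem{AKM} S. Adams, R. Koteck\'y and S. M\"uller, \emph{Strict convexity of the surface tension for non-convex potentials}, arXiv:1606.09541.

\bibitem{AW} S. Armstrong and W. Wu, \emph{$C^2$ regularity of the surface tension for the $\nabla\phi$ interface model}, Comm. Pure Appl. Math. 75 (2022).

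\bibitem{BCM} M. Bachmayr, A. Cohen and G. Migliorati, \emph{Sparse polynomial approximation of parametric elliptic PDEs. Part I: affine coefficients}, ESAIM Math. Model. Numer. Anal. 51 (2017); arXiv:1509.07045.

\bibitem{Ba} A. Barvinok, \emph{Integrating products of quadratic forms}, preprint, 2020.

\bibitem{BP} E. Berkson and H. Porta, \emph{Semigroups of analytic functions and composition operators}, Michigan Math. J. 25 (1978).

\bibitem{BK} M. Biskup and R. Koteck\'y, \emph{Phase coexistence of gradient Gibbs states}, Probab. Theory Related Fields 139 (2007).

\bibitem{BS} M. Biskup and H. Spohn, \emph{Scaling limit for a class of gradient fields with nonconvex potentials}, Ann. Probab. 39 (2011).

\bibitem{Bo} L. Bondesson, \emph{Generalized Gamma Convolutions and Related Classes of Distributions and Densities}, Lecture Notes in Statistics 76, Springer, 1992.

\bibitem{BrS} D. Brydges and T. Spencer, \emph{Fluctuation estimates for sub-quadratic gradient field actions}, J. Math. Phys. 53 (2012).

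\bibitem{BY} D. Brydges and H.-T. Yau, \emph{Grad $\phi$ perturbations of massless Gaussian fields}, Comm. Math. Phys. 129 (1990).

\bibitem{Bu} S. Buchholz, \emph{Phase transitions for a class of gradient fields}, Probab. Theory Related Fields 179 (2021).

\bibitem{CD} C. Cotar and J.-D. Deuschel, \emph{Decay of covariances, uniqueness of ergodic component and scaling limit for a class of $\nabla\phi$ systems with non-convex potential}, Ann. Inst. Henri Poincar\'e Probab. Stat. 48 (2012).

\bibitem{CDM} C. Cotar, J.-D. Deuschel and S. M\"uller, \emph{Strict convexity of the free energy for a class of non-convex gradient models}, Comm. Math. Phys. 286 (2009).

\bibitem{Fu} T. Funaki, \emph{Stochastic interface models}, Lecture Notes in Mathematics 1869, Springer, 2005.

\bibitem{FS} T. Funaki and H. Spohn, \emph{Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model}, Comm. Math. Phys. 185 (1997).

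\bibitem{GK} K. Gaw\k{e}dzki and A. Kupiainen, \emph{Block spin renormalization group for dipole gas and $(\nabla\phi)^4$}, Ann. Physics 147 (1983).

\bibitem{Ge} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, second edition, De Gruyter, 2011.

\bibitem{LS} E. H. Lieb and A. D. Sokal, \emph{A general Lee--Yang theorem for one-component and multicomponent ferromagnets}, Comm. Math. Phys. 80 (1981).

\bibitem{MSS} A. Marcus, D. Spielman and N. Srivastava, \emph{Interlacing families II: mixed characteristic polynomials and the Kadison--Singer problem}, Ann. of Math. 182 (2015).

\bibitem{Ott} S. Ott, \emph{Weak mixing and analyticity of the pressure in the Ising model}, Comm. Math. Phys. 377 (2020).

\bibitem{Sh} S. Sheffield, \emph{Random Surfaces}, Ast\'erisque 304, 2005.

\bibitem{Ye} Z. Ye, \emph{Models of gradient type with sub-quadratic actions}, J. Math. Phys. 60 (2019).

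\end{thebibliography}

\end{document}
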